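# Exact construction of optimal binary search trees in time nearly linear in the number of searches

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the construction of a binary search tree on $n$ keys that minimises the total cost of $m$ recorded searches, successful or not. Knuth's dynamic program takes $\mathcal O(n^2)$ time, and whether this can be beaten has been open since 1971. We give a deterministic exact method that takes $\mathcal O((n+m)\log^3 n)$ time, however the searches are spread over the keys. A pruned version takes $\mathcal O(n\,m^{0.372}\log^{5/2}(n+m))$ time, which is polynomially faster than quadratic for every $m\le n^{2.69}$. For arbitrary access probabilities we obtain a tree within $\varepsilon$ comparisons per search of the optimum in $\mathcal O((n/\varepsilon)\log^4(n/\varepsilon))$ time. Earlier methods with vanishing error needed about $n^{1.6}$ time. The exact problem with unrestricted weights is not resolved.

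## 1. INTRODUCTION

Many ordered tables are built once and then searched repeatedly. Examples include dictionaries of words, the keyword tables of compilers and static database indices. The popularity of each key is usually known from a sample, such as a text corpus or a query log. One then wants the search tree that would have served this sample most cheaply. We concentrate on this setting, in which the weights are counts and their sum $m$ is the size of the sample.

The standard exact method is still that of Knuth (1971), which reduced the $\mathcal O(n^3)$ cost of the dynamic program of Gilbert and Moore (1959) to $\mathcal O(n^2)$. Faster exact methods need special inputs. If every search is unsuccessful, $\mathcal O(n\log n)$ time suffices (Hu and Tucker, 1971; Garsia and Wachs, 1977). If every weight is at least a constant fraction of the average, Larmore (1987) achieves $\mathcal O(n^{1.6})$. To our knowledge no near-linear bound was available even when all counts are bounded by a constant.

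We show that the quadratic table of the dynamic program never has to be formed. The table is determined by its non-zero second differences, and for integer counts there are no more of these than the cost of the optimal tree. We reach the table through $\mathcal O(\log(n+m))$ lower bounds, each as sparse as the table itself. Each is obtained from the last by one application of a known algorithm for multiplying sparse Monge matrices. Pruning intervals of large weight then extends the range of the method well beyond $m=n^2$.

Section 2 fixes notation and reviews existing methods. Section 3 gives the new method, its cost, and its extensions to larger counts and to real weights. Section 4 works through some families of inputs, and Section 5 discusses what remains open. All proofs are in the Supplementary Material that follows.

## 2. BACKGROUND

There are $n\ge2$ keys, numbered $1,\dots,n$, and $n+1$ gaps, numbered $0,\dots,n$. Key $k$ lies between gaps $k-1$ and $k$. We call keys and gaps *items*. Key $k$ is sought $p_k$ times, and $q_i$ searches end in gap $i$. These counts are non-negative integers with sum $m\ge1$. Running times refer to a word RAM with words of $\Theta(\log(n+m))$ bits.

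For $0\le i\le j\le n$, the *interval* $(i,j)$ consists of the keys $i+1,\dots,j$ and the gaps $i,\dots,j$. Its weight is
$$w(i,j)=q_i+p_{i+1}+q_{i+1}+\dots+p_j+q_j=\beta_j-\alpha_i,$$
where $\alpha_i=\sum_{k=1}^{i}(q_{k-1}+p_k)$ and $\beta_j=\alpha_j+q_j$.

A *tree on* $(i,j)$ has these keys as its nodes and these gaps as its leaves, in symmetric order. The word "node" always refers to a key. The root has depth 0, and the number of *levels* is the largest number of nodes on a path from the root. Let $w(v)$ be the total count of the items in the subtree of node $v$. The number of comparisons made by all the searches is
$$\mathrm{cost}(T)=\sum_v w(v). \tag{1}$$
Let $c(i,j)$ be the least cost of a tree on $(i,j)$. We seek a tree attaining $C=c(0,n)$. A balanced tree shows that $C\le m\lceil\log_2(n+1)\rceil$.

### 2.1 Approximate methods

Choosing each root so as to balance the weight on its two sides is fast. A rule of this kind uses at most two comparisons per search more than the entropy of the access distribution (Mehlhorn, 1977). Its distance from the optimum is not guaranteed to vanish. Larmore (1987) obtained an error of $o(1)$ per search in $\mathcal O(n^{1.6})$ time. Karpinski, Larmore and Rytter (1996) gave further sequential and parallel versions of that result.

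### 2.2 Exact methods

*Knuth's method.* Conditioning on the root gives $c(i,i)=0$ and
$$c(i,j)=w(i,j)+\min_{i<k\le j}\{c(i,k-1)+c(k,j)\}. \tag{2}$$
Knuth showed that the best root moves monotonically with $i$ and $j$, so all entries can be found in $\mathcal O(n^2)$ time. Yao (1980) traced this to a quadrangle inequality for $c$. Any method that fills in the whole table needs quadratic time.

*Larmore's method.* Subtree weights in an optimal tree decay geometrically with depth (Hirschberg, Larmore and Molodowitch, 1986). Larmore (1987) therefore tabulates only the intervals of small weight and treats the top of the tree separately. This is subquadratic provided that intervals of small weight contain few keys.

*Sparse Monge products.* For a matrix $A$ write
$$\Delta A(i,j)=A(i,j)+A(i+1,j-1)-A(i,j-1)-A(i+1,j).$$
The matrix is *Monge* if $\Delta A\ge0$ wherever it is defined. Its *core* is the list of non-zero values of $\Delta A$, with their positions. Its *condensed form* consists of the core, the first row and the first column. The min-plus product is $(A\otimes B)(i,j)=\min_k\{A(i,k)+B(k,j)\}$. The following result, which builds on Tiskin (2015) and Russo (2012), is the only external theorem we need.

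**Theorem 2.1** (Gawrychowski, Gorbachev and Kociumaka, 2025). *Let $A$ and $B$ be Monge matrices of compatible shapes, each with at most $N$ rows and columns, whose cores have $\delta$ entries in total. Then $A\otimes B$ is Monge. Its condensed form can be computed deterministically from those of $A$ and $B$ in $\mathcal O((N+\delta)\log N)$ time.*

Gorbachev and Kociumaka (2025) used the fact that integer Monge matrices with small differences have small cores to compute weighted edit distances. Repeated Monge products, with dense matrices, were used to construct trees in parallel by Atallah et al. (1989).

## 3. A SPARSE EXACT METHOD

Recursion (2) resembles a matrix product, but $c$ appears on both sides. The usual remedy is to limit the height of the tree and raise the limit one level at a time (Itai, 1976; Wessner, 1976). That does not suit us. Under a height limit, one extra key can force the whole tree to be rearranged, and we lose control of the second differences. We instead approach $c$ from below.

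Put
$$a_k=q_{k-1}+p_k+q_k,\qquad s_j=a_1+\dots+a_j,\qquad s_0=0.$$
In every tree, the subtree of key $k$ has weight at least $a_k$. For $h\ge0$, charge the top $h$ levels in full and charge each deeper node only this minimum:
$$\mathrm{cost}_h(T)=\sum_{\mathrm{depth}(v)<h}w(v)+\sum_{\mathrm{depth}(v)\ge h}a_v.$$
Let $c_h(i,j)$ be the least value of $\mathrm{cost}_h$ over trees on $(i,j)$. Then $c_0(i,j)=s_j-s_i$ and $c_h(i,i)=0$. For $i<j$,
$$c_{h+1}(i,j)=w(i,j)+\min_{i<k\le j}\{c_h(i,k-1)+c_h(k,j)\}. \tag{3}$$

For an interval $(x,y)$ with at least two keys, call $D_h(x,y)=\Delta c_h(x,y)$ its *mass*. Let $\varphi=(1+\sqrt5)/2$ and
$$H=2+\lfloor\log_\varphi m\rfloor+\lceil\log_2(n+1)\rceil.$$

**Theorem 3.1.** *For every $h\ge0$ the following hold.*

*(i) We have $c_h\le c$, with equality when $h\ge H$.*

*(ii) The masses are non-negative integers, and*
$$c_h(i,j)=s_j-s_i+\sum_{i\le x,\ y\le j}D_h(x,y). \tag{4}$$

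*(iii) The total mass is at most $C$. The intervals whose first key is $k$ have total mass at most $ha_k$, and so do the intervals whose last key is $k$.*

**Proof.** See Section S2. □

The bounds in (iii) hold because adding a key at the end of an interval is cheap. Each non-zero mass is at least one, so they also bound the number of intervals that have to be stored.

To carry out (3) on this representation, set $M=(n+3)m$. Given a list $R$ of intervals with positive masses $D$, define for all $0\le i,j\le n$
$$A_R(i,j)=s_j-s_i+\sum_{(x,y)\in R:\ i\le x,\ y\le j}D(x,y)+M\max(i-j,0). \tag{5}$$
The last term stops the matrix product from choosing a root outside the interval.

Algorithm 1 also takes a threshold $\theta$. An interval $(i,j)$ is *live* if $i=j$ or $w(i,j)\le\theta$. Only live intervals are kept. With $\theta=m$ every interval is live and nothing is pruned.

---

**Algorithm 1: Sparse construction of the cost table.**

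**Input:** The counts $p_1,\dots,p_n$ and $q_0,\dots,q_n$, and a threshold $1\le\theta\le m$.

**Initialise:** Set $R=\emptyset$.

**Iterate** for $h=1,\dots,H$:

1. Form the condensed forms of $A_R$ without its last column and of $A_R$ without its first row.
2. Use Theorem 2.1 to obtain the condensed form of their product,
$$Q(i,j)=\min_{1\le k\le n}\{A_R(i,k-1)+A_R(k,j)\}.$$
3. Replace $R$ by those core entries $(x,y)$ of $Q$ that are live and have $y-x\ge3$, with masses $\Delta Q(x,y)$.
4. For $1\le k<n$, add $(k-1,k+1)$ to $R$ with mass $\min(a_k,a_{k+1})-q_k$, provided that the interval is live and this mass is positive.

**Output** the list $R$.

---

### 3.1 Computational cost without pruning

The output gives $c(i,j)=A_R(i,j)$ on every live interval. From these values an optimal tree can be read off using (2).

**Theorem 3.2.** *Algorithm 1 with $\theta=m$ yields an optimal tree in time*
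$$\mathcal O\Big(H\log n\,\Big[\,n+\min\Big\{C,\ \sum_{k=1}^n\min(n,Ha_k)\Big\}\Big]\Big). \tag{6}$$
*In particular, an optimal tree can always be found in $\mathcal O((n+m)\log^3n)$ time.*

**Proof.** See Section S3. □

When $n\le m\le n^{\mathcal O(1)}$, building the optimal tree therefore takes only $\mathcal O(\log^2n)$ times as long as running the recorded searches in it. The second term of the minimum shows that a few very large counts do little harm.

### 3.2 Pruning for larger counts

If most counts exceed $n$, the bound (6) is no better than Knuth's. In this case we take $\theta<m$ and, following Larmore (1987), treat the top of the tree separately.

What is new is the number of intervals that survive pruning. By Theorem 3.1(iii), a key with small $a_k$ is the first or last key of few intervals with positive mass. On the other hand, few keys with large $a_k$ fit into one live interval. Together these facts leave only $\mathcal O(n\sqrt{H\theta})$ survivors, whatever the counts are.

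**Theorem 3.3.** *Let $\gamma=1/(2+\log_2\varphi)<0.3712$. An optimal tree can be found in time*
$$\mathcal O\big(n\,m^{\gamma}\log^{5/2}(n+m)\big).$$

**Proof.** See Section S4. □

This is polynomially faster than quadratic whenever $m\le n^b$ for a fixed $b<2+\log_2\varphi=2.694\ldots$

### 3.3 Real-valued probabilities

Now suppose that the items have arbitrary access probabilities. Then (1) is the expected number of comparisons per search. We assume that a probability can be rounded to word precision in constant time.

**Theorem 3.4.** *For every $0<\varepsilon\le1$, a tree whose expected cost exceeds the optimum by at most $\varepsilon$ can be found in $\mathcal O((n/\varepsilon)\log^4(n/\varepsilon))$ time.*

**Proof.** See Section S5. □

Every search makes at least one comparison, so this tree is also within a factor $1+\varepsilon$ of the optimum. Taking $\varepsilon=1/\log_2 n$ gives vanishing error in $\mathcal O(n\log^5n)$ time.

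## 4. EXAMPLES

*Equal counts.* Let all $p_k=1$ and all $q_i=0$. An interval with $\ell$ keys has optimal cost $\sum_{r=1}^{\ell}(1+\lfloor\log_2r\rfloor)$. For $\ell\ge2$, its final mass is one if $\ell$ is a power of two and zero otherwise. The final list has exactly $C-n$ entries, so the bound $C$ on its length is essentially attained.

*Zipf's law.* Let the $r$th most popular item have count $\lfloor n/r\rfloor$, with the items in any order. Then $m=\mathcal O(n\log n)$, and an optimal tree is found in $\mathcal O(n\log^4n)$ time.

*Random counts.* Let the counts be random non-negative integers with bounded means. They need not be independent. Theorem 3.2 gives an expected running time of $\mathcal O(n\log^3n)$.

*Large counts.* For arbitrary counts of size at most $n$, Theorem 3.3 gives $\mathcal O(n^{1.743})$ time. Suppose instead that $m$ is bounded by any polynomial in $n$, and that at most $n^{1-\eta}$ of the counts exceed $n^{1-\eta}$, where $0<\eta\le1$. Then (6) is $\mathcal O(n^{2-\eta}\log^3n)$.

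## 5. DISCUSSION

Given a record of the searches, an optimal binary search tree can be built in time linear in the size of the input, up to logarithmic factors. This settles the exponent of the problem in that form. The quadratic bound is also broken for all counts with sum up to $n^{2.69}$, and arbitrary probabilities admit a near-linear approximation scheme.

Two limitations should be stated. First, we do not improve on $\mathcal O(n^2)$ for the exact problem with unrestricted weights. Our sparsity bounds use the fact that a positive integer is at least one, and they give nothing when the masses can be arbitrarily small. Secondly, the method does not cover trees of restricted height, since the insertion used to prove Theorem 3.1(iii) may violate the restriction.

## SUPPLEMENTARY MATERIAL

### S1. The depth of optimal trees

The following facts are standard (compare Hirschberg, Larmore and Molodowitch, 1986). We include a proof that allows zero counts.

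**Lemma S1.** *Consider any non-negative integer counts with sum at most $m$, and any interval. In every optimal tree, a node of depth $d$ has weight at most $m\varphi^{1-d}$. If the subtrees of weight zero are rebuilt as balanced trees, the result is an optimal tree with at most $H$ levels.*

**Proof.** Let $v,u,x$ be nodes such that $u$ is a child of $v$ and $x$ is a child of $u$. We claim that
$$w(u)+w(x)\le w(v). \tag{7}$$
By symmetry, assume that $u$ is the left child of $v$.

If $x$ is the left child of $u$, rotate $u$ above $v$. Node $u$ takes over the old interval of $v$. The new subtree of $v$ is disjoint from that of $x$, so its weight is at most $w(v)-w(x)$.

If $x$ is the right child of $u$, lift $x$ above both by a double rotation. Node $x$ takes over the old interval of $v$. The new subtrees of $u$ and $v$ are disjoint, so their weights sum to at most $w(v)$.

In either case no other node changes weight, and the cost increases by at most $w(v)-w(u)-w(x)$. Optimality gives (7).

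Let $w_0\ge\dots\ge w_d$ be the weights along the path to a node of depth $d$. We have $w_{d-t}\ge\varphi^{t-1}w_d$ for $t=0,1$. By (7) and $\varphi^2=\varphi+1$, this extends to all $t\le d$. Hence $w_d\le m\varphi^{1-d}$.

A positive weight is at least one, so the nodes of positive weight occupy at most $2+\lfloor\log_\varphi m\rfloor$ levels. Rebuilding a subtree of weight zero leaves the cost unchanged, and a balanced subtree has at most $\lceil\log_2(n+1)\rceil$ levels. □

### S2. Proof of Theorem 3.1

**Part (i).** Since $a_v\le w(v)$, we have $c_h\le c$.

Now let $h\ge H$ and let $T$ be any tree on $(i,j)$. Call an item *deep* if it lies in the subtree of a node of depth $h$. Let $z$ be the total count of the deep items. Write $\mathrm{cost}'$ for the cost obtained when their counts are set to zero.

A deep item lies in the subtrees of exactly $h$ nodes of depth less than $h$. For any other item, every node whose subtree contains it has depth less than $h$. Therefore
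$$\mathrm{cost}_h(T)\ \ge\sum_{\mathrm{depth}(v)<h}w(v)\ =\ \mathrm{cost}'(T)+hz.$$
By Lemma S1, some tree $T'$ that minimises $\mathrm{cost}'$ has at most $H$ levels. Thus
$$c(i,j)\le\mathrm{cost}(T')\le\mathrm{cost}'(T')+Hz\le\mathrm{cost}'(T)+hz\le\mathrm{cost}_h(T).$$
Minimising over $T$ gives $c(i,j)\le c_h(i,j)$.

**Part (ii).** The masses are clearly integers. For every $h$ we have $c_h(k,k)=0$ and $c_h(k-1,k)=a_k$. Hence, for $x<j$, the following sum telescopes:
$$\sum_{y=x+2}^{j}D_h(x,y)=c_h(x,j)-c_h(x+1,j)-a_{x+1}. \tag{8}$$
Summing over $x=i,\dots,j-1$ gives (4).

Non-negativity follows from the next lemma, which also proves Algorithm 1 correct.

**Lemma S2.** *Fix $\theta$. Suppose that $D_h\ge0$ on live intervals, and that $R$ lists exactly the live intervals with $D_h>0$, together with their masses. Then $D_{h+1}\ge0$ on live intervals. One iteration of Algorithm 1 produces the corresponding list for $h+1$, in $\mathcal O((n+|R|)\log n)$ time.*

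**Proof.** Apply $\Delta$ to the terms of (5).

- The term $s_j-s_i$ contributes nothing.
- An entry $(x,y)$ of $R$ contributes its mass at position $(x,y)$ and nothing elsewhere.
- The last term contributes $M$ at each position $(i,i+1)$ and nothing elsewhere.

So $A_R$ is Monge and its core has $n+|R|$ entries. The two submatrices in Step 1 are also Monge. Their condensed forms can be written down in $\mathcal O(n+|R|)$ time using prefix sums. By Theorem 2.1, $Q$ is Monge and the iteration takes the stated time.

Every subinterval of a live interval is live. Comparing (4) with (5) therefore shows that $A_R=c_h$ on live intervals.

Let $(i,j)$ be live with $i<j$, and consider the candidates $k$ in the definition of $Q(i,j)$. If $i<k\le j$, the candidate equals $c_h(i,k-1)+c_h(k,j)$, which is at most $nm$. If $k\le i$ or $k>j$, one summand is non-negative and the other is at least $M-s_n$. Since $s_n\le2m$, such a candidate exceeds $nm$ and is never the minimum. By (3),
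$$c_{h+1}(i,j)=w(i,j)+Q(i,j). \tag{9}$$

If $(x,y)$ is live and $y-x\ge3$, then (9) applies to all four entries in $\Delta c_{h+1}(x,y)$. As $\Delta w=0$, we obtain $D_{h+1}(x,y)=\Delta Q(x,y)\ge0$. These are the masses recorded in Step 3.

For an interval with two keys, (3) gives
$$c_{h+1}(k-1,k+1)=(a_k+a_{k+1}-q_k)+\min(a_k,a_{k+1}).$$
Its mass is therefore $\min(a_k,a_{k+1})-q_k$. This is non-negative because $q_k$ is a summand of both $a_k$ and $a_{k+1}$. These are the masses recorded in Step 4. □

Since $D_0=0$, the lemma applies inductively from $R=\emptyset$. Taking $\theta=m$ shows that all masses are non-negative.

**Part (iii).** By (4) and part (i), the total mass is $c_h(0,n)-s_n\le C$.

By (8), the intervals with first key $k$ have total mass
$$c_h(k-1,n)-c_h(k,n)-a_k.$$
Take a tree attaining $c_h(k,n)$. Replace its leftmost leaf, which is gap $k$, by the node $k$ with leaves $k-1$ and $k$. The new node is charged $a_k$ whatever its depth, and the old nodes keep their depths. Each ancestor of the new node gains weight $q_{k-1}+p_k\le a_k$, and at most $h$ ancestors are charged by their weight. Hence
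$$c_h(k-1,n)\le c_h(k,n)+a_k+ha_k,$$
as required. The statement for last keys follows by reversing the order of the items. □

### S3. Proof of Theorem 3.2

We first explain, for any $\theta$, how trees are recovered from the output $R$. By Lemma S2 and Theorem 3.1(i), $c=A_R$ on live intervals.

To evaluate $A_R$, insert the masses in decreasing order of $x$ into a segment tree indexed by $y$. Keep every version of the segment tree by copying the path that changes. This takes $\mathcal O((n+|R|)\log n)$ time. Each value $A_R(i,j)$ then needs one prefix-sum query, which takes $\mathcal O(\log n)$ time.

Given a live interval with at least one key, build a balanced tree if its weight is zero. Otherwise scan its keys for a minimiser in (2) and recurse on both sides. The resulting tree is optimal. By Lemma S1, scanning occurs on at most $H$ levels. Optimal trees for any family of disjoint live intervals are therefore recovered in $\mathcal O(nH\log n)$ time in total.

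Now take $\theta=m$. Each listed mass is at least one, and at most $n$ intervals have a given first key. Theorem 3.1(iii) gives, at every iteration,
$$|R|\le\min\Big\{C,\ \sum_{k=1}^n\min(n,Ha_k)\Big\}.$$
Summing the cost in Lemma S2 over the $H$ iterations and adding the cost of recovery proves (6).

If $m\le n^2$, then $H=\mathcal O(\log n)$ and $C=\mathcal O(m\log n)$, so (6) is $\mathcal O((n+m)\log^3n)$. If $m>n^2$, Knuth's method already meets this bound. □

### S4. Proof of Theorem 3.3

**The length of the pruned list.** Put $\tau=\sqrt{\theta/H}$. Call key $k$ *light* if $a_k\le\tau$ and *heavy* otherwise. At any iteration, Theorem 3.1(iii) shows that at most $2nH\tau$ listed intervals have a light first or last key.

Now fix a first key, and consider the longest live interval $(x,y)$ that starts with it, if there is one. We have
$$\sum_{k=x+1}^{y}a_k\le2w(x,y)\le2\theta.$$
This interval therefore contains at most $2\theta/\tau$ heavy keys. So at most $2n\theta/\tau$ live intervals have a heavy last key. Altogether,
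$$|R|\le2nH\tau+2n\theta/\tau=4n\sqrt{H\theta}.$$
Algorithm 1 and the query structure of Section S3 thus take time
$$\mathcal O\big(n\sqrt\theta\,H^{3/2}\log n\big). \tag{10}$$

**Multiplying a vector by the live part of the table.** Let $B(i,j)=c(i,j)$ when $(i,j)$ is a live interval, and let $B(i,j)=\infty$ otherwise. Let $u$ be a vector whose entries are integers or $\infty$. We claim that
$$(u\otimes B)(j)=\min_i\{u(i)+B(i,j)\},\qquad 0\le j\le n,$$
can be computed, together with minimisers, in $\mathcal O(n\log^2n)$ time.

The live intervals ending at $j$ are those with $l(j)\le i\le j$, where $l$ is non-decreasing and can be found in linear time. Using prefix counts, set aside each $j$ for which $u$ is infinite throughout this range. For the remaining $j$, the smallest minimiser is non-decreasing in $j$.

To see this, suppose that $j<j'$ have smallest minimisers $i>i'$. Then $i'<i\le j<j'$ and $(i',j')$ is live. Hence so are $(i',j)$ and $(i,j')$. By the choice of minimisers,
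$$u(i)+c(i,j)<u(i')+c(i',j),\qquad u(i')+c(i',j')\le u(i)+c(i,j').$$
Adding these gives
$$c(i,j)+c(i',j')-c(i',j)-c(i,j')<0.$$
By (4) with $h=H$, the left-hand side is the total mass of the intervals $(x,y)$ with $i'\le x<i$ and $j<y\le j'$. This contradicts Theorem 3.1(ii).

We can therefore find the minimiser for the middle value of $j$ by scanning, split the range of $i$ there, and recurse on both halves. This uses $\mathcal O(n\log n)$ evaluations of $B$, each taking $\mathcal O(\log n)$ time. The claim follows.

**The top of the tree.** Define $B_0=B$ and
$$B_{t+1}(i,j)=\min\Big\{B(i,j),\ \ \beta_j-\alpha_i+\min_{1\le k\le n}\big[B_t(i,k-1)+B_t(k,j)\big]\Big\}.$$
Induction on $t$ gives three facts.

1. $B_t(i,j)=\infty$ whenever $i>j$.
2. Every finite value $B_t(i,j)$ is the cost of some tree on $(i,j)$.
3. If $T$ is a tree on $(i,j)$ in which every node of depth $t$ has weight at most $\theta$, then $B_t(i,j)\le\mathrm{cost}(T)$.

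For the third fact, if $t=0$ or $T$ has no nodes, then $(i,j)$ is live and $B_t(i,j)\le B(i,j)=c(i,j)$. Otherwise take $k$ to be the root of $T$ and apply the induction hypothesis to its two subtrees.

Set $d=1+\lceil\log_\varphi(m/\theta)\rceil$. By Lemma S1, every node of depth $d$ in an optimal tree has weight at most $\theta$. Hence $B_d(0,n)=C$.

We never form the matrices $B_t$. Given a vector $u$, compute
$$v=(u-\alpha)\otimes B_t,\qquad v'(0)=\infty,\qquad v'(k)=v(k-1)\quad(1\le k\le n).$$
Then, entry by entry,
$$u\otimes B_{t+1}=\min\{u\otimes B,\ (v'\otimes B_t)+\beta\}.$$
A product with $B_{t+1}$ thus needs two products with $B_t$ and one with $B$. A product with $B_d$ needs $2^{d+1}-1$ products with $B$.

Apply this to the vector with $u(0)=0$ and all other entries infinite. Entry $n$ of the result is $C$. With $\lambda=1/\log_2\varphi$, the time taken is
$$\mathcal O\big(n\,(m/\theta)^{\lambda}\log^2n\big). \tag{11}$$
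Tracing back the stored minimisers gives the top of an optimal tree, with disjoint live intervals hanging from it. These are completed as in Section S3.

**The choice of threshold.** Take $\theta=\lceil m^{2\gamma}\rceil$, which is at most $m$. The definition of $\gamma$ gives $\lambda(1-2\gamma)=\gamma$. Both (10) and (11) are then $\mathcal O(n\,m^\gamma\log^{5/2}(n+m))$. □

### S5. Proof of Theorem 3.4

Write $H_N$ for the value of $H$ when $m=N$. Let $N$ be the least power of two with $N\ge(2n+1)H_N/\varepsilon$. Then $N=\mathcal O((n/\varepsilon)\log(n/\varepsilon))$.

Replace each probability $\pi$ by the count $\lfloor N\pi\rfloor$. These counts have a positive sum that is at most $N$. By Theorem 3.2 and Lemma S1, we can find an optimal tree $T$ for them, with at most $H_N$ levels, in $\mathcal O(N\log^3n)$ time.

Let $T^*$ be optimal for the probabilities. Write $\mathrm{cost}_\pi$ for the cost under the probabilities and $\mathrm{cost}$ for the cost under the counts. Rounding lowers each of the $2n+1$ values $N\pi$ by less than one, so
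$$N\,\mathrm{cost}_\pi(T)\le\mathrm{cost}(T)+(2n+1)H_N\le\mathrm{cost}(T^*)+\varepsilon N\le N\big(\mathrm{cost}_\pi(T^*)+\varepsilon\big).$$
Dividing by $N$ completes the proof. □
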